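\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dist}{dist}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{On Dyck Presentations of Minimal Subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We present subshifts over a countable group $G$ by means of directed graphs that are spread over $G$ and labelled in the Dyck inverse monoid $\mathcal D_N$. We introduce a Property $(D_N)$ of groups that expresses the existence of such a graph. All non-amenable groups have Property $(D_2)$, and so do the finitely generated solvable groups of exponential growth. The group $\Z^2$ has Property $(D_1)$.

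We prove that over a group with Property $(D_2)$ the topological conjugacy of free minimal subshifts is a universal countable Borel equivalence relation. Over a non-amenable group this holds already for the subshifts on two symbols. For these groups this answers a question of Gao, Jackson and Seward.

We show that over a group with Property $(D_1)$ the same relation is not treeable. In particular, the conjugacy of Toeplitz subshifts over $\Z^2$ is not hyperfinite.

Over every group with Property $(D_1)$ we also construct a subshift that is conjugate to the disjoint union of two copies of itself. This subshift has no characteristic measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countably infinite group and let $A$ be a finite alphabet. The group acts on $A^G$ by
$$
(gy)(h)=y(g^{-1}h),\qquad g,h\in G,\ y\in A^G,
$$
and a subshift is a non-empty closed invariant subset of $A^G$. A subshift is minimal if all of its orbits are dense, and it is free if no $g\neq1$ fixes one of its points. The continuous equivariant maps between subshifts are the block maps. A block map is a factor map if it is onto, and a topological conjugacy if it is bijective. The subshifts in $A^G$ form a compact metrizable space under the Vietoris topology. We write $\TC(G,A)$ for the relation of topological conjugacy on the Borel set of free minimal subshifts in $A^G$. This is a Borel equivalence relation with countable classes.

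A Borel equivalence relation $\mathcal E$ is reducible to another one, $\mathcal F$, if there is a Borel map $f$ such that
$$
x\mathrel{\mathcal E}x'\iff f(x)\mathrel{\mathcal F}f(x').
$$
A countable Borel equivalence relation is universal if all countable Borel equivalence relations are reducible to it. The orbit relation of the free group $F_2$ on $\{0,1\}^{F_2}$ is universal \cite{DJK}. A relation is hyperfinite if it is an increasing union of Borel equivalence relations with finite classes. It is treeable if its classes are the components of an acyclic Borel graph. Hyperfinite relations are treeable, and universal relations are not \cite{JKL}.

Clemens \cite{C} proved that the conjugacy of arbitrary subshifts over $\Z$ is universal. Gao, Jackson and Seward \cite[Chapter 9]{GJS2} extended this to the free subshifts over any group that is not locally finite. They showed that $\TC(G,\{0,1\})$ is never smooth and that it is hyperfinite for locally finite $G$, and they asked for its complexity over the other groups. Sabok and Tsankov \cite{ST} took up this question for Toeplitz subshifts. They proved that the conjugacy of Toeplitz subshifts over a non-amenable residually finite group is not amenable, and therefore not hyperfinite. For classes of Toeplitz subshifts over $\Z$ there are upper bounds in \cite{ST} and \cite{Ka}. To our knowledge the literature contains no group for which the conjugacy of minimal subshifts is universal, and no amenable group for which it fails to be hyperfinite.

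Our use of the Dyck inverse monoid was suggested by Krieger's presentations of subshifts \cite{Kr} (see also \cite{HIK}). There the edges of a finite directed graph are labelled in a semigroup with zero, and a path is admissible if the product of its labels is not zero. The basic example is the Dyck inverse monoid $\mathcal D_N$ \cite{NP}. It has generators $e^-,e^+$, where $e$ ranges over a set $E$ of $N$ letters, and relations
$$
e^-f^+=\begin{cases}\mathbf 1,&\text{if $e=f$,}\\ 0,&\text{if $e\neq f$,}\end{cases}\qquad e,f\in E.
$$
It acts by partial maps on the words over $E$, with $e^-$ appending the letter $e$ and $e^+$ removing it. We place a graph with labels in $\mathcal D_N$ on the group itself, in such a way that all of its paths are admissible. Each vertex then carries a word, its address. If the symbol at a vertex is made to depend on its address, then multiplication by a generator of $\mathcal D_N$ becomes a block map. The empty address occurs above every group element, and this makes the construction compatible with minimality.

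In Section 2 we introduce Property $(D_N)$, which says that such a graph exists. We prove that non-amenable groups have Property $(D_2)$, as do the finitely generated solvable groups that are not virtually nilpotent, and that $\Z^2$ has Property $(D_1)$. In Section 3 we provide a minimal proximal subshift, which serves as a system of coordinates that every block map has to respect.

In Section 4 we assume Property $(D_2)$. Given finitely many continuous maps of a compact zero-dimensional space $K$, we construct free minimal subshifts $X_x$, $x\in K$, such that $X_{x'}$ is a factor of $X_x$ precisely if $x'$ lies in the forward orbit of $x$. It follows that \emph{$\TC(G,A)$ is universal for a suitable alphabet $A$} (Corollary \ref{cor:universal}). To record the values of a fixed function along an orbit is the usual way to obtain such reductions (compare \cite{C,Ma}). In Section 5 we prove that \emph{$\TC(G,\{0,1\})$ is universal for every non-amenable group $G$} (Theorem \ref{thm:binary}). The use of a paradoxical decomposition to store information in a small alphabet goes back to Seward \cite{S}.

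In Section 6 we show that Property $(D_1)$ rules out treeability, and that \emph{the conjugacy of free Toeplitz subshifts in $\{0,1\}^{\Z^2}$ is not treeable} (Theorem \ref{thm:toeplitz}). For groups that have only Property $(D_1)$ this is a lower bound, and we do not determine the exact complexity. Our results do not apply to $G=\Z$.

In Section 7 we turn to characteristic measures, which are the probability measures that are invariant under all automorphisms of a subshift. Frisch and Tamuz \cite{FT} remark that they know of no subshift, over any countable group, that lacks such a measure. Examples that are not subshifts are given in \cite{FSZ}, and for recent sufficient conditions over $\Z$ see \cite{CCKP}. We obtain a subshift without a characteristic measure over every group with Property $(D_1)$, in particular over $\Z^2$.

\section{Property $(D_N)$}

Let $E$ be a set of $N$ letters. We denote the set of words over $E$ by $E^*$, the empty word by $\varepsilon$, and the length of a word $\alpha$ by $|\alpha|$. We regard $E^*\cup\{\infty\}$ as the one-point compactification of the discrete set $E^*$. Let $k\in\N$, and let $S\subset G$ be finite, $1\in S=S^{-1}$. We call the elements $(g,i)$ of $G\times\{1,\dots,k\}$ vertices, and we say that $(g,i)$ lies above $g$. For a map
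$$
a:G\times\{1,\dots,k\}\to E^*\cup\{\infty\}
$$
we formulate three conditions, in which $g\in G$, $1\leq i\leq k$, $\alpha\in E^*$ and $e\in E$:

\medskip
\noindent(P1) $a(g,1)=\varepsilon$.

\smallskip
\noindent(P2) If $a(g,i)=\alpha$, then $a(gs,j)=\alpha e$ for some $s\in S$ and some $j$.

\smallskip
\noindent(P3) If $a(g,i)=\alpha e$, then $a(gs,j)=\alpha$ for some $s\in S$ and some $j$.
\medskip

\noindent We say that $G$ has Property $(D_N)$ if for some $k$ and $S$ there is a map that satisfies (P1--3). We call $a(u)$ the address of the vertex $u$. With $k$ and $S$ fixed, we denote the set of all such maps by $\Lambda$. The sets $\{a:a(u)=\alpha\}$, $\alpha\in E^*$, are clopen. Therefore $\Lambda$ is a compact metrizable space, on which $G$ acts by $(ha)(g,i)=a(h^{-1}g,i)$.

We fix an order on $S\times\{1,\dots,k\}$. For $a\in\Lambda$, for a vertex $u=(g,i)$ with address in $E^*$, and for $e\in E$, we set
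$$
u\cdot e=(gs,j),
$$
where $(s,j)$ is the first pair that is as in (P2). We call $(s,j)$ the pointer from $u$ to $u\cdot e$. By iteration we obtain vertices $u\cdot\beta$, $\beta\in E^*$, with
$$
a(u\cdot\beta)=a(u)\beta .
$$
The vertex $(g,1)\cdot\beta$ lies above a point of $gS^{|\beta|}$, and it is a locally constant function of $a$. Draw an edge with label $e^-$ from $u$ to $u\cdot e$, and an edge with label $e^+$ in the opposite direction. The label of a path then carries the address of its source to the address of its target, so no path has label zero in $\mathcal D_N$.

\begin{lemma}\label{lem:closure}
\textup{(a)} If there is a map that satisfies \textup{(P1)} and \textup{(P2)}, then $G$ has Property $(D_N)$.

\textup{(b)} Property $(D_2)$ implies Property $(D_N)$ for all $N\in\N$.

\textup{(c)} If a quotient of a subgroup of $G$ has Property $(D_N)$, then so has $G$.
\end{lemma}
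\begin{proof}
(a) Keep the addresses of the vertices $(g,1)\cdot\beta$, $g\in G$, $\beta\in E^*$, and replace all other addresses by $\infty$. Conditions (P1) and (P2) persist, and (P3) holds since $S=S^{-1}$.

(b) Let $2^m\geq N$, and identify $E$ with a set of $N$ words of length $m$ over two letters. Replace every address that is not a concatenation of these words by $\infty$, and replace $S$ by $S^m$.

(c) Let $\pi$ map the subgroup $G_0$ onto a group for which $a_0$ satisfies (P1--3). With $r$ ranging over representatives of the left cosets of $G_0$, set
$$
a(rh,i)=a_0(\pi(h),i),\qquad h\in G_0,
$$
and take for $S$ a finite symmetric set that contains $1$ and a lift of the set that belongs to $a_0$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $M$ be a set, and let $\theta_e:M\to M$, $e\in E\cup\{0\}$, be injective maps with pairwise disjoint images. Let there be given non-empty sets $M(g)\subset M$, $g\in G$, of bounded cardinality, and a finite set $S_0\subset G$, such that
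\begin{equation}
\theta_e(M(g))\subset\bigcup_{s\in S_0}M(gs),\qquad g\in G,\ e\in E\cup\{0\}.\tag{2.1}
\end{equation}
Then $G$ has Property $(D_N)$.
\end{lemma}
\begin{proof}
Give the point
$$
\theta_{e_n}\circ\dots\circ\theta_{e_1}\circ\theta_0(y),\qquad y\in M,\ e_1,\dots,e_n\in E,\ n\geq0,
$$
the address $e_1\cdots e_n$. This is unambiguous, since the maps are injective and have disjoint images. Give the other points of $M$ the address $\infty$. Let $k>\card M(g)$ for all $g$. Set $a(g,1)=\varepsilon$, and let $a(g,2),\dots,a(g,k)$ list the addresses of the points of $M(g)$, filled up with $\infty$. Let $S\supset S_0\cup S_0^2$. For $i>1$ Condition (P2) follows from (2.1). For $i=1$ choose $y\in M(g)$ and apply (2.1) twice, to locate the point $\theta_e(\theta_0(y))$, which has address $e$. Apply Lemma \ref{lem:closure}(a).
\end{proof}

By F\o lner's criterion a non-amenable group has a finite subset $B$, $1\in B=B^{-1}$, such that
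\begin{equation}
\card(FB)\geq2\card F\qquad\text{for all finite }F\subset G.\tag{2.2}
\end{equation}

\begin{proposition}\label{prop:nonamenable}
A non-amenable group has Property $(D_2)$.
\end{proposition}
\begin{proof}
By (2.2), $\card(FB^2)\geq3\card F$. Hall's marriage theorem yields three injective maps $\theta_e:G\to G$ with disjoint images, such that $\theta_e(g)\in gB^2$. Apply Lemma \ref{lem:criterion} with $M=G$ and $M(g)=\{g\}$.
\end{proof}

\begin{proposition}\label{prop:solvable}
A finitely generated solvable group that is not virtually nilpotent has Property $(D_2)$.
\end{proposition}
\begin{proof}
By a theorem of Groves \cite{G} (see \cite{B}) such a group has a subgroup of finite index that maps onto a group $H$ of affine maps $z\mapsto\kappa z+c$ of a field, where $H$ is not virtually nilpotent. Since $H$ is finitely generated, we can take the field to be finitely generated. Some multiplier $\kappa$ has infinite order, for otherwise $H$ would be virtually abelian. By \cite[Lemma 4.1]{T} the field embeds into a locally compact field, in which this multiplier has absolute value different from $1$. By Lemma \ref{lem:closure}(c) it is enough to treat $H$.

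After a change of origin $H$ contains a map $z\mapsto\mu z$, $|\mu|<1$. It also contains a non-trivial translation, since it is not abelian. Conjugating this translation by powers of $z\mapsto\mu z$, we find in $H$ translations by three distinct vectors $t_e$, $e\in E\cup\{0\}$, with $|t_e|\leq\frac14$. Let $\lambda$ be a power of $\mu$ such that
\begin{equation}
2|\lambda|\leq|t_e-t_f|\leq\tfrac12,\qquad e\neq f,\tag{2.3}
\end{equation}
and let $b_e\in H$ be given by $b_e(z)=\lambda z+t_e$.

Call two maps $\kappa z+c$ and $\kappa'z+c'$ close if $\kappa=\kappa'$ and $|c-c'|<|\kappa|$. Then $h$ and $h'$ are close precisely if $h^{-1}h'$ is a translation by a vector of absolute value less than $1$. In particular, closeness is invariant under left multiplication. Let $M\subset H$ be maximal among the sets in which no two distinct elements are close, and let $M(h)$ be the set of elements of $M$ that are close to $h$. The sets $M(h)$ are non-empty, and by local compactness their cardinality is bounded. For $y\in M$ choose
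$$
\theta_e(y)\in M(yb_e).
$$
Suppose that $\theta_e(y)=\theta_f(y')$. Then $y(z)=\kappa z+c$ and $y'(z)=\kappa z+c'$ with the same $\kappa$, and
$$
|\kappa(t_e-t_f)+c-c'|<2|\kappa\lambda| .
$$
By (2.3) this gives first $|c-c'|<|\kappa|$, hence $y=y'$, and then $e=f$.

For $y\in M(h)$ the element
$$
h^{-1}\theta_e(y)=(h^{-1}y)\,b_e\,\bigl((yb_e)^{-1}\theta_e(y)\bigr)
$$
has the form $z\mapsto\lambda z+c$, $|c|\leq2$. By local compactness there is a finite set $S_0\subset H$ such that every element of $H$ of this form is close to an element $s$ of $S_0$. If $s$ is close to $h^{-1}\theta_e(y)$, then $\theta_e(y)\in M(hs)$. This confirms (2.1), and Lemma \ref{lem:criterion} applies.
\end{proof}

For $N=1$ we identify an address with its length. We call a map on $\Z^2$ Toeplitz if every point lies in a coset of a subgroup of finite index on which the map is constant. The graph in the next proof is the H-tree that is used in circuit layout. Its branches are placed according to $2$-adic valuations, like the lines in Robinson's tiling \cite{R}.

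\begin{proposition}\label{prop:plane}
The group $\Z^2$ has Property $(D_1)$. The map $a$ can be chosen such that $g\mapsto(a(g,i))_{1\leq i\leq k}$ is Toeplitz and has no non-zero period.
\end{proposition}
\begin{proof}
Let $I_j$, $j\geq0$, be the set of $m\in\Z$ such that $3m+1$ is an odd multiple of $2^j$. The sets $I_j$ partition $\Z$, the set $I_j$ is a coset of $2^{j+1}\Z$, and
$$
I_j=\{m\in\Z:\dist(m,I_{j+1})=2^j\}.
$$
For $0\leq t\leq2^j$ set
\begin{align*}
H(j,t)&=\{m:\dist(m,I_{j+1})=t\}\times I_j,\\
V(j,t)&=I_{j+1}\times\{m:\dist(m,I_{j+1})=t\}.
\end{align*}
Then $H(j,0)=V(j,2^j)$ and $V(j,0)=H(j+1,2^{j+1})$. Let $R_1,R_2,\dots$ be the sequence that lists, successively for $j=0,1,2,\dots$, the sets
$$
H(j,2^j),\dots,H(j,1),\ V(j,2^j),\dots,V(j,1).
$$
Every point of $R_n$ is adjacent to a point of $R_{n+1}$, and conversely. Also $R_1=I_0\times I_0$ is a coset of $2\Z^2$. The sets $H(j,t)$ in the list are pairwise disjoint, since the second coordinate determines $j$, and then the first one determines $t$. In the same way the sets $V(j,t)$ in the list are pairwise disjoint.

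Let $k=3$ and $S=\{-1,0,1\}^2$. Set $a(g,1)=0$. Set $a(g,2)=n$ if $g\in R_n$ and $R_n$ was listed as a set $H(j,t)$, and set $a(g,3)=n$ if $g\in R_n$ and $R_n$ was listed as a set $V(j,t)$. Let the remaining addresses be $\infty$. Then (P1--3) hold. For $g\in I_i\times I_j$ the addresses above $g$ are repeated along $g+2^{\max\{i,j\}+2}\Z^2$. A period of $a$ preserves all the sets $H(j,2^j)=I_j\times I_j$, and is therefore zero.
\end{proof}

\begin{corollary}\label{cor:groups}
Let $G$ be finitely generated, and linear or virtually solvable. If $G$ is not virtually nilpotent, then it has Property $(D_2)$. If $G$ is not virtually cyclic, then it has Property $(D_1)$.
\end{corollary}
\begin{proof}
By the Tits alternative \cite{T} the group is non-amenable or virtually solvable. A finitely generated virtually nilpotent group that is not virtually cyclic contains $\Z^2$. Apply Lemma \ref{lem:closure} and Propositions \ref{prop:nonamenable}, \ref{prop:solvable} and \ref{prop:plane}.
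\end{proof}

\section{Proximal subshifts}

An action of $G$ on a compact Hausdorff space $W$ is proximal if the orbit closure of every point of $W\times W$ meets the diagonal. The first lemma is the standard construction of an almost one-to-one extension (compare \cite{D}).

\begin{lemma}\label{lem:minimal}
Let $G$ act minimally on a compact Hausdorff space $W$. Let $\psi:W\to A^G$ be an equivariant map that is continuous at every point of a non-empty invariant set $W_0$. Then the closure of $\psi(W_0)$ is a minimal subshift. If $W$ is proximal, then so is this subshift.
\end{lemma}
\begin{proof}
Let $\widetilde W$ be the closure of $\{(w,\psi(w)):w\in W_0\}$ in $W\times A^G$. The only point of $\widetilde W$ with first coordinate $w\in W_0$ is $(w,\psi(w))$. A non-empty closed invariant subset of $\widetilde W$ projects onto $W$. It therefore contains all of these points, and is equal to $\widetilde W$. Thus $\widetilde W$ is minimal.

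If $W$ is proximal and $w\in W_0$, then the orbit closure of any pair of points of $\widetilde W$ contains a pair with first coordinates $(w,w)$. Such a pair lies on the diagonal. The subshift in question is the projection of $\widetilde W$ to $A^G$, and it inherits both properties.
\end{proof}

\begin{lemma}\label{lem:proximal}
Over a group with Property $(D_2)$ there is an uncountable minimal proximal subshift.
\end{lemma}
\begin{proof}
The vertices $(1,1)\cdot\beta$, $|\beta|=n$, are distinct, so $\card S^n\geq2^n/k$. Hence the subgroup that is generated by $S$ is not virtually nilpotent.

Frisch, Tamuz and Vahidi Ferdowsi \cite{FTV} proved that a countable group has a proximal action without a fixed point, on a compact Hausdorff space, unless it is FC-hypercentral. The finitely generated subgroups of an FC-hypercentral group are virtually nilpotent \cite{Mc}. It follows that $G$ has a minimal proximal action on a compact Hausdorff space $Q$ with more than one point. (For non-amenable groups this is classical, see \cite{Gl}.)

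Let $O\subset Q$ be open, non-empty and not dense, and set
$$
\psi(q)(g)=1_O(g^{-1}q),\qquad q\in Q,\ g\in G.
$$
The points whose orbit avoids the boundary of $O$ are dense by Baire's theorem, and $\psi$ is continuous at these points. Lemma \ref{lem:minimal} yields a minimal proximal subshift with more than one point. A finite proximal system has only one point. The subshift is therefore infinite, and by minimality it has no isolated points.
\end{proof}

\begin{lemma}\label{lem:unique}
There is at most one block map from a minimal subshift $X$ into a proximal subshift $P$.
\end{lemma}
\begin{proof}
For two such maps $\pi,\pi'$ the set $\{(\pi(y),\pi'(y)):y\in X\}$ is minimal and meets the diagonal. It is therefore contained in the diagonal.
\end{proof}

\section{A family of minimal subshifts}

In this section $G$ has Property $(D_2)$. Let $K$ be a compact metrizable zero-dimensional space, and let $T$ be a non-empty finite set of continuous maps of $K$ into itself. We write
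$$
\tau x=t_1(t_2(\cdots t_d(x))),\qquad \tau=t_1\cdots t_d\in T^*,\ x\in K,
$$
so that $(\tau t)x=\tau(tx)$. Let $(C_n)_{n\in\N}$ be a sequence in which every clopen subset of $K$, including the empty set, occurs infinitely often.

We set $E=T\times\{0,1\}$, and we choose $k$ and $S$ by Lemma \ref{lem:closure}(b) such that $\Lambda\neq\emptyset$. For $\tau=t_1\cdots t_d$ and $n\in\N$ we denote by $\tau^{(n)}\in E^*$ the word whose $i$-th letter is $(t_i,1)$ if $i=n$, and is $(t_i,0)$ otherwise.

Let $P$ be an uncountable minimal proximal subshift. Let $Z$ be a free subshift, which exists over every countable group \cite{GJS1}. We choose a minimal set
$$
W\subset\Lambda\times P\times Z,
$$
and we write its points as $w=(a_w,p_w,z_w)$. The map $w\mapsto p_w$ is onto $P$. Note that a non-empty invariant $G_\delta$ subset of $W$ is dense.

Let $W_1$ be the set of points of $W$ at which all the functions $w\mapsto a_w(u)$ are locally constant. Its complement is the union of the boundaries of the closed sets $\{w:a_w(u)=\infty\}$, so $W_1$ is an invariant dense $G_\delta$. Call $p\in P$ regular if every $g\in G$ that fixes $p$ fixes a neighbourhood of $p$ pointwise. The regular points also form an invariant dense $G_\delta$, since the other points lie on the boundaries of fixed point sets. We can therefore choose
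$$
w_*\in W_1\quad\text{such that $p_*=p_{w_*}$ is regular.}
$$
The set
$$
W_0=\{w\in W_1:p_w\notin Gp_*\}
$$
is invariant, and it is dense because $P$ is uncountable.

We choose inductively clopen neighbourhoods $V_1\supset V_2\supset\cdots$ of $p_*$ that shrink to $p_*$, and points $w_n\in W_0$ that converge to $w_*$, such that
\begin{equation}
p_{w_n}\in V_n\setminus V_{n+1},\tag{4.1}
\end{equation}
and such that
\begin{equation}
\text{every $h\in S^{2n}$ fixes $V_n$ pointwise or satisfies $hV_n\cap V_n=\emptyset$.}\tag{4.2}
\end{equation}
Here (4.2) holds for all sufficiently small $V_n$, by the regularity of $p_*$. Once $V_n$ is chosen, take $w_n\in W_0$ close to $w_*$ with $p_{w_n}\in V_n$, and then take $V_{n+1}$ so small that it misses $p_{w_n}$. We set
$$
\iota(p)=\begin{cases}n,&\text{if $p\in V_n\setminus V_{n+1}$, $n\in\N$,}\\0,&\text{if $p\notin V_1$ or $p=p_*$.}\end{cases}
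$$
The function $\iota$ is locally constant on $P\setminus\{p_*\}$.

Let $w\in W$. We say that a vertex $u$ is active for $w$, with type $(n,\tau)\in\N\times T^*$, if there is a $g\in G$ such that
\begin{equation}
\iota(g^{-1}p_w)=n,\qquad u=(g,1)\cdot\tau^{(n)},\tag{4.3}
\end{equation}
where the edges are those of $a_w$.

\begin{lemma}
An active vertex has only one type.
\end{lemma}
\begin{proof}
The address of the vertex determines $\tau$. Suppose that it has types $(n,\tau)$ and $(m,\tau)$, $n<m$, with witnesses $g$ and $g'$. Then $\tau^{(n)}=\tau^{(m)}$, which implies that $|\tau|<n$. The vertex lies above a point of $gS^{|\tau|}\cap g'S^{|\tau|}$, so
$$
h=g'^{-1}g\in S^{2n}.
$$
The point $q=g^{-1}p_w$ lies in $V_n\setminus V_{n+1}$, and $hq=g'^{-1}p_w$ lies in $V_m\subset V_{n+1}$. Thus $h$ moves $q$ to another point of $V_n$, contrary to (4.2).
\end{proof}

If $u$ has type $(n,\tau)$ and $t\in T$, then we set
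$$
u_t=\begin{cases}u\cdot(t,1),&\text{if $n=|\tau|+1$,}\\u\cdot(t,0),&\text{otherwise.}\end{cases}
$$
By (4.3) the vertex $u_t$ is active, with type $(n,\tau t)$.

For $x\in K$ and $w\in W$ we define a configuration $y_x(w)$ on $G$. Its symbol at $g$ consists of $p_w(g)$, of $z_w(g)$, and of one record for each of the $k$ vertices $u$ above $g$. If $u$ is not active, then its record is blank. If $u$ has type $(n,\tau)$, then its record consists of the pointers from $u$ to the vertices $u_t$, $t\in T$, and of the bit
$$
1_{C_n}(\tau x).
$$
The symbols range over a finite alphabet $A$ that does not depend on $x$, and $y_x:W\to A^G$ is equivariant. We set
$$
X_x=\overline{y_x(W_0)},\qquad x\in K.
$$
For a vertex $u$ with address in $E^*$ we also set
$$
G_u(w)=\{g\in G:(g,1)\cdot a_w(u)=u\}.
$$
This set is finite, and it contains all possible witnesses for (4.3). On each of the clopen sets $\{w:a_w(u)=\alpha\}$, $\alpha\in E^*$, the set $G_u(w)$ and the vertices $u\cdot e$, $e\in E$, are locally constant functions of $w$.

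\begin{lemma}\label{lem:family}
The subshifts $X_x$ are free and minimal, and the map $x\mapsto X_x$ is Borel.
\end{lemma}
\begin{proof}
Let $w\in W_0$ and let $u$ be a vertex. The address of $u$ is constant near $w$. If it is $\infty$, then the record of $u$ is blank near $w$. Otherwise the record is determined by the address, by the set $G_u$, by the vertices $u\cdot e$, and by the values $\iota(g^{-1}p_w)$, $g\in G_u$. These values are constant near $w$, since $g^{-1}p_w\neq p_*$. Thus $y_x$ is continuous at $w$, and $X_x$ is minimal by Lemma \ref{lem:minimal}. It is free, since it maps into $Z$.

For fixed $w\in W_0$ the map $x\mapsto y_x(w)$ is continuous, and $X_x$ is the orbit closure of $y_x(w)$. The map that assigns to a point its orbit closure is Borel.
\end{proof}

\begin{lemma}\label{lem:block}
For $t\in T$ there is a block map $\varphi_t$ of $A^G$ such that
$$
\varphi_t(y_x(w))=y_{tx}(w),\qquad x\in K,\ w\in W.
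$$
\end{lemma}
\begin{proof}
Let $\varphi_t$ replace the bit at every non-blank vertex by the bit that is found by following the pointer for $t$ (by $0$, if a blank is found there), and let it change nothing else. In $y_x(w)$, at a vertex of type $(n,\tau)$, the new bit is $1_{C_n}((\tau t)x)=1_{C_n}(\tau(tx))$.
\end{proof}

\begin{lemma}\label{lem:rigid}
If there is a block map $\varphi:X_x\to X_{x'}$, then $x'\in T^*x$.
\end{lemma}
\begin{proof}
Denote by $p(y)$ the $P$-component of a configuration $y$. Denote by $\rho(y)$ its bit at the vertex $(1,1)$, with $\rho(y)=0$ if the record there is blank. For all $w\in W$ with $\iota(p_w)=n\in\N$ the vertex $(1,1)$ has type $(n,\varepsilon)$. Since $V_n\setminus V_{n+1}$ is clopen, it follows that
$$
\rho(y')=1_{C_n}(x'),\qquad y'\in X_{x'},\ p(y')\in V_n\setminus V_{n+1}.
$$
By Lemma \ref{lem:unique}, $p\circ\varphi=p$ on $X_x$. In view of (4.1) we obtain
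\begin{equation}
\rho(\varphi(y_x(w_n)))=1_{C_n}(x'),\qquad n\in\N.\tag{4.4}
\end{equation}

There is a finite set $F\subset G$ such that $\rho(\varphi(y))$ depends only on the restriction of $y$ to $F$. Let $U$ be the set of vertices above $F$ whose address for $w_*$ lies in $E^*$. For $u\in U$ let $\tau_u\in T^*$ be the word of the first components of this address. We prove that
\begin{equation}
x'\in\{\tau_ux:u\in U\}.\tag{4.5}
\end{equation}
Assume the contrary, and choose a clopen set $C$ that contains $x'$ and none of the points $\tau_ux$.

Since $w_*\in W_1$ and $p_*$ is regular, there is a neighbourhood $O$ of $w_*$ with the following properties.

\smallskip
\noindent(i) The restrictions of $p_w$ and $z_w$ to $F$, and the addresses of the vertices above $F$, are constant on $O$.

\noindent(ii) For $u\in U$ the set $G_u=G_u(w)$ and the vertices $u\cdot e$, $e\in E$, are constant on $O$.

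\noindent(iii) For $u\in U$ and $g\in G_u$ such that $g^{-1}p_*\neq p_*$, the value $\iota(g^{-1}p_w)$ is constant on $O$.

\noindent(iv) For $u\in U$ and $g\in G_u$ such that $g^{-1}p_*=p_*$, one has $g^{-1}p_w=p_w$ on $O$.
\smallskip

\noindent Choose $m,n\in\N$ such that
$$
w_m,w_n\in O,\qquad C_m=\emptyset,\qquad C_n=C,\qquad m,n>|\tau_u|+1\quad(u\in U).
$$
We compare the records of $y_x(w_m)$ and $y_x(w_n)$ at a vertex $u$ above $F$. If $u\notin U$, then both are blank. For $u\in U$ there are two cases.

Suppose that some $g\in G_u$ fixes $p_*$, and that all second components of the address of $u$ are $0$. By (iv) and (4.1) the vertex $u$ has type $(m,\tau_u)$ for $w_m$ and type $(n,\tau_u)$ for $w_n$. In both records the pointers lead to the vertices $u\cdot(t,0)$, $t\in T$, and in both the bit is $0$, by the choice of $C_m$ and $C_n$.

In the remaining case an element of $G_u$ that fixes $p_*$ cannot be a witness for (4.3), neither for $w_m$ nor for $w_n$. Indeed, by (iv) it would require the address to be $\tau_u^{(m)}$ or $\tau_u^{(n)}$, and all second components of these two words are $0$. By (ii) and (iii) the other elements of $G_u$ give rise to the same type for $w_m$ as for $w_n$, if they give rise to any. Again the two records are equal.

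Together with (i) this shows that $y_x(w_m)$ and $y_x(w_n)$ agree on $F$. By (4.4) then $1_\emptyset(x')=1_C(x')$, which is false. This proves (4.5).
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ have Property $(D_2)$, and let $T$ be a non-empty finite set of continuous maps of a compact metrizable zero-dimensional space $K$ into itself. There are a finite alphabet $A$ and a Borel map $x\mapsto X_x$ from $K$ to the free minimal subshifts in $A^G$, such that $X_{x'}$ is a factor of $X_x$ if and only if $x'\in T^*x$.

If $T$ consists of homeomorphisms and is closed under inverses, then $X_x$ and $X_{x'}$ are topologically conjugate if and only if $x'\in T^*x$.
\end{theorem}
\begin{proof}
Apply Lemmas \ref{lem:family}, \ref{lem:block} and \ref{lem:rigid}. The map $\varphi_t$ carries $X_x$ onto $X_{tx}$. In the case of homeomorphisms, $\varphi_{t^{-1}}\circ\varphi_t$ is the identity on $y_x(W_0)$, and therefore on $X_x$.
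\end{proof}

\begin{corollary}\label{cor:universal}
If $G$ has Property $(D_2)$, then there is a finite alphabet $A$ such that $\TC(G,A)$ is a universal countable Borel equivalence relation. This applies to all non-amenable groups, and to all finitely generated linear or solvable groups of exponential growth.
\end{corollary}
\begin{proof}
Take $K=\{0,1\}^{F_2}$, and for $T$ the shifts by two free generators and their inverses. Apply Theorem \ref{thm:main}, Proposition \ref{prop:nonamenable} and Corollary \ref{cor:groups}.
\end{proof}

\section{Two symbols}

\begin{lemma}\label{lem:binary}
Over a non-amenable group $G$ there is a subshift $Y$ such that for every finite alphabet $A$ the subshift $Y\times A^G$ is topologically conjugate to a subshift in $\{0,1\}^G$.
\end{lemma}
\begin{proof}
Let $B$ be as in (2.2), and set $b=\card B$. With an $r\in\N$ that will be chosen below, set $L=4r(b+1)$. Let $Y$ be the set of triples $(M,\theta_0,\theta_1)$ with the following properties.

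\smallskip
\noindent(Y1) $M\subset G$, $MB^{4r}=G$, and $v^{-1}v'\notin B^{4r}$ for distinct $v,v'\in M$.

\noindent(Y2) The maps $\theta_0,\theta_1:M\to M$ are injective and have disjoint images, and $\theta_i(v)\in vB^L$ for $v\in M$, $i=0,1$.
\smallskip

\noindent We write the pair $(v^{-1}\theta_0(v),v^{-1}\theta_1(v))$ at $v\in M$ and a blank elsewhere. In this way $Y$ becomes a closed invariant set of configurations.

To see that $Y\neq\emptyset$, choose $M$ maximal subject to the last requirement of (Y1). Then $MB^{4r}=G$. For a finite set $F\subset M$ every point of $FB^{4rb}$ lies in $vB^{4r}$ for some $v\in M\cap FB^L$. By (2.2),
$$
\card(M\cap FB^L)\geq2^{4rb}\,b^{-4r}\card F\geq2\card F,
$$
and Hall's theorem yields $\theta_0$ and $\theta_1$.

Set $\Delta=B^L\times B^L\times\{0,1\}$. We show that for large $r$ there are non-empty sets $J_\delta\subset B^r$, $\delta\in\Delta$, such that
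\begin{equation}
gJ_\delta=J_{\delta'}\quad\text{implies}\quad g=1,\ \delta=\delta'.\tag{5.1}
\end{equation}
Let $n=\card B^r$, so that $n\geq2^r$. If a non-empty set $J\subset B^r$ satisfies $gJ=J$, $g\neq1$, then $g\in B^rB^r$, and $J$ is a union of orbits of $g$, each with at least two elements. There are at most $n^22^{n/2}$ such sets $J$. Moreover, a non-empty set has at most $n$ left translates that are contained in $B^r$. It is therefore enough that
$$
\frac{2^n-1-n^22^{n/2}}{n}\geq2b^{2L},
$$
and this holds for large $r$, since $L$ is linear in $r$.

Now let $A$ be a finite alphabet. Fix an injection of $A^{B^{4r}}$ into $\{0,1\}^q$, for some $q\in\N$. Let $(M,\theta_0,\theta_1)\in Y$ and $y\in A^G$. By (Y2) the points
$$
\theta_1^j(\theta_0(v)),\qquad v\in M,\ 0\leq j<q,
$$
are pairwise distinct. Store at these points the $q$ bits that encode the block $(y(vh))_{h\in B^{4r}}$, and store $0$ at the other points of $M$. Every $v\in M$ now carries an element $\delta(v)$ of $\Delta$, made up of its symbol in $Y$ and of the stored bit. Assign to $((M,\theta_0,\theta_1),y)$ the indicator function of
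$$
\bigcup_{v\in M}vJ_{\delta(v)}.
$$
This defines a block map.

By (Y1) two points $g,g'$ of this union lie in the same set $vJ_{\delta(v)}$ if and only if $g^{-1}g'\in B^{2r}$. The union therefore determines these sets. By (5.1) it determines $M$ and the elements $\delta(v)$, and with them $\theta_0$, $\theta_1$ and the stored bits. Since $MB^{4r}=G$, it determines $y$. The block map is injective.
\end{proof}

\begin{theorem}\label{thm:binary}
For every countable non-amenable group $G$ the topological conjugacy of free minimal subshifts in $\{0,1\}^G$ is a universal countable Borel equivalence relation.
\end{theorem}
\begin{proof}
In the proof of Corollary \ref{cor:universal} carry out the construction of Section 4 with the free subshift $Z\times Y$ in place of $Z$. All the subshifts $X_x$ are then contained in $Y\times A^G$, for one finite alphabet $A$. Apply Lemma \ref{lem:binary}.
\end{proof}

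\section{Property $(D_1)$ and treeability}

Let $G$ have Property $(D_1)$, and let $\Sigma$ be a finite set. For $x\in\Sigma^{\Z_+}$ and $a\in\Lambda$ we define a configuration $\eta_x(a)$, again with one record for each vertex. The record of a vertex with address $\infty$ is blank. The record of a vertex with address $n\in\Z_+$ consists of the entry $x(n)$, of the forward pointer, which leads to a vertex with address $n+1$, and, if $n>0$, of a backward pointer. The backward pointer is the first pair $(s,j)$ that is as in (P3). The map $\eta_x$ is equivariant. Following $n$ forward pointers from $(1,1)$ one finds the entry $x(n)$. This takes place within a finite window, so
\begin{equation}
\text{every point in the closure of $\eta_x(\Lambda)$ determines $x$.}\tag{6.1}
\end{equation}

We use two facts on treeability. A Borel subequivalence relation of a treeable countable Borel equivalence relation is treeable, and so is the restriction of a treeable relation to a Borel set \cite[Section 3]{JKL}. The orbit relation of an essentially free, ergodic, probability measure preserving action of an infinite countable group with Kazhdan's property (T) is not treeable \cite{AS}.

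Let $\Sigma=\F_2^3$, and make $K=\Sigma^{\Z_+}$ a module over $\F_2[t]$ by setting $(tx)(n)=x(n+1)$. The group
$$
\Gamma=\mathrm{SL}_3(\F_2[t])
$$
acts on the compact group $K$ by automorphisms. It has property (T), being a lattice in $\mathrm{SL}_3(\F_2((t^{-1})))$ (see \cite{BHV}). The dual module is $\F_2[t]^3$, with the transposed action. Every non-zero character has an infinite orbit, so the action is ergodic for the Haar measure. The fixed points of an element $\gamma\neq1$ annihilate the infinite group $(\gamma^{\mathsf T}-1)\F_2[t]^3$, so they form a null set. It follows that the orbit relation $\mathcal E_\Gamma$ on $K$ is not treeable.

\begin{lemma}\label{lem:linear}
For $\gamma\in\Gamma$ there is a block map $\varphi_\gamma$ such that
$$
\varphi_\gamma(\eta_x(a))=\eta_{\gamma x}(a),\qquad x\in K,\ a\in\Lambda.
$$
\end{lemma}
\begin{proof}
Write $\gamma=\sum_d\gamma_dt^d$, with matrices $\gamma_d$ over $\F_2$. Then
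$$
(\gamma x)(n)=\sum_d\gamma_d\,x(n+d).
$$
At a vertex with address $n$ the entry $x(n+d)$ is found by following $d$ forward pointers.
\end{proof}

\begin{theorem}\label{thm:tree}
If $G$ has Property $(D_1)$, then there is a finite alphabet $A$ such that $\TC(G,A)$ is not treeable, and in particular not hyperfinite. This applies to all finitely generated linear or solvable groups that are not virtually cyclic.
\end{theorem}
\begin{proof}
Let $Z$ be a free subshift, and let $W\subset\Lambda\times Z$ be a minimal set. As in Section 4, let $W_1$ be the invariant dense set of points at which all addresses are locally constant. The map
$$
(a,z)\mapsto(\eta_x(a),z)
$$
is continuous at the points of $W_1$. By Lemma \ref{lem:minimal} the closure $X_x$ of the image of $W_1$ is a free minimal subshift. As in Lemma \ref{lem:family} the map $x\mapsto X_x$ is Borel, and by (6.1) it is injective. By Lemma \ref{lem:linear} the subshifts $X_x$ and $X_{\gamma x}$ are conjugate, by means of $\varphi_\gamma$ and $\varphi_{\gamma^{-1}}$.

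Thus $\mathcal E_\Gamma$ is Borel isomorphic to a subequivalence relation of a restriction of $\TC(G,A)$, and $\TC(G,A)$ cannot be treeable. For the last assertion apply Corollary \ref{cor:groups}.
\end{proof}

A Toeplitz subshift over $\Z^2$ is the orbit closure of a Toeplitz configuration. Such a subshift is minimal.

\begin{theorem}\label{thm:toeplitz}
There is a Borel set of free Toeplitz subshifts in $\{0,1\}^{\Z^2}$ on which topological conjugacy is not treeable.
\end{theorem}
\begin{proof}
Let $a$ be as in Proposition \ref{prop:plane}, and let $X_x$ be the orbit closure of $\eta_x(a)$. The symbol of $\eta_x(a)$ at $g$ is a function of the addresses above $g+S$, so $\eta_x(a)$ is Toeplitz. An element of $\Z^2$ that fixes one point of the minimal subshift $X_x$ fixes all of its points, and is therefore a period of $\eta_x(a)$. The address of a non-blank vertex is the number of backward pointers that can be followed from it in succession. Hence a period of $\eta_x(a)$ is a period of $a$, and $X_x$ is free. As before, $x\mapsto X_x$ is Borel and injective, and $X_x$ is conjugate to $X_{\gamma x}$, $\gamma\in\Gamma$.

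To pass to two symbols, number the symbols $1,\dots,\ell$, and set $m=\ell+2$. Replace the symbol $i$ by the $m\times m$ block that has a $1$ at the places $(0,0)$, $(1,0)$ and $(i,1)$, and a $0$ elsewhere. This turns $\eta_x(a)$ into a Toeplitz configuration, whose orbit closure we denote by $X_x'$. Two horizontally adjacent symbols $1$ occur only at the corners of the blocks. Therefore $X'_x$ is the disjoint union of $m^2$ translates of a clopen copy of $X_x$, on which $m\Z^2$ acts as $\Z^2$ acts on $X_x$. It follows that $X'_x$ is free, that it determines $x$, and that a conjugacy of $X_x$ onto $X_{\gamma x}$ extends to a conjugacy of $X'_x$ onto $X'_{\gamma x}$. Conclude as in the proof of Theorem \ref{thm:tree}.
\end{proof}

\section{Subshifts without a characteristic measure}

We keep the notation of Section 6, now with $\Sigma=\{0,1\}$. Here the block maps will satisfy the relations of $\mathcal D_2$.

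\begin{theorem}
Over every group with Property $(D_1)$, in particular over $\Z^2$, there is a subshift that is topologically conjugate to the disjoint union of two copies of itself. No Borel probability measure on this subshift is invariant under all of its automorphisms.
\end{theorem}
\begin{proof}
Let $X$ be the closure of
$$
\{\eta_x(a):x\in\{0,1\}^{\Z_+},\ a\in\Lambda\}.
$$
For $c\in\{0,1\}$ let $X^{(c)}$ be the set of points of $X$ that have the entry $c$ at the vertex $(1,1)$. The sets $X^{(0)},X^{(1)}$ are clopen and partition $X$. The points $\eta_x(a)$ with $x(0)=c$ form a dense invariant subset of $X^{(c)}$, so $X^{(c)}$ is a subshift.

Let $\psi$ be the block map that replaces every entry by the entry at the end of the forward pointer. Let $\varphi_c$ be the block map that replaces every entry by the entry at the end of the backward pointer, and by $c$ where there is no backward pointer. With $cx$ denoting the sequence $x$ preceded by $c$, one has
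$$
\varphi_c(\eta_x(a))=\eta_{cx}(a),\qquad\psi(\eta_{cx}(a))=\eta_x(a).
$$
By continuity $\varphi_c$ is a topological conjugacy of $X$ onto $X^{(c)}$, with inverse $\psi$. This proves the first assertion.

Both
$$
\{X^{(0)},X^{(1)}\}\qquad\text{and}\qquad\{X^{(0)},\varphi_1(X^{(0)}),\varphi_1(X^{(1)})\}
$$
are partitions of $X$ into clopen subshifts that are conjugate to $X$. Any two members of such a partition are exchanged by an automorphism of $X$. A characteristic measure would therefore give $X^{(0)}$ both the mass $\frac12$ and the mass $\frac13$.
\end{proof}

\end{document}
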